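\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\es}{\varnothing}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}
\title{Time change equivalence of Borel \( \PSL_2(\R) \)-flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which orbit equivalences between free Borel actions of \( \PSL_2(\R) \) can be turned into time changes. Up to an amenable set, they are exactly those that preserve the bounded Euler class up to sign. We deduce that the theorem of Rudolph and Feldman on \( \R^d \)-flows fails for this group: there are continuum many orbit equivalent flows no two of which are time change equivalent.
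\end{abstract}

\maketitle

\section{Introduction}

Let \( G \) be a connected Lie group. By a \emph{\( G \)-flow} we mean a free Borel action of \( G \) on a standard Borel space. An \emph{orbit equivalence} between \( G \)-flows \( X \) and \( Y \) is a Borel bijection \( \phi : X \to Y \) that maps each orbit onto an orbit. Every orbit is a copy of \( G \), so one may ask the bijection to respect its topology.

\begin{definition}
An orbit equivalence is a \emph{time change equivalence} if it is a homeomorphism on every orbit, and a \emph{smooth} time change equivalence if it is a \( C^\infty \)-diffeomorphism on every orbit. Orbit equivalences \( \phi, \psi : X \to Y \) are \emph{parallel} if \( \phi(x) \) and \( \psi(x) \) lie in the same orbit for all \( x \).
\end{definition}

The basic problem of the subject is to find what a time change remembers that an orbit equivalence does not. For measure preserving \( \R \)-flows it remembers a great deal, and one obtains the theory of Kakutani equivalence \cite{ORW}. In higher dimensions the difference disappears.

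\begin{theorem}[D.~Rudolph \cite{Rud}, J.~Feldman \cite{Fel}]\label{thm:RF}
Let \( d \ge 2 \). Any nonsingular orbit equivalence between ergodic \( \R^d \)-flows is parallel to a smooth time change equivalence on an invariant conull set.
\end{theorem}

The Borel theory was started by B.~Miller and C.~Rosendal \cite{MR}, who settled the case \( d = 1 \) and asked about \( d \ge 2 \). K.~Slutsky answered their question, first up to a compressible set \cite{Slu1} and then in full \cite{Slu2}.

\begin{theorem}[B.~Miller and C.~Rosendal, K.~Slutsky]
Any two \( \R^d \)-flows without Borel transversals are smoothly time change equivalent.
\end{theorem}

M.~Berm\'udez \cite{Ber} carried the classification over to amenable measured foliations by surfaces. All of these arguments exhaust the orbits by bounded pieces, and so depend on amenability. For center-free simple groups of higher rank, orbit equivalence of ergodic probability preserving flows again implies time change equivalence, but for a different reason: by R.~Zimmer's rigidity theorem \cite{Zim}, such flows are conjugate up to an automorphism of the group.

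Neither mechanism is available for \( \PSL_2(\R) \), and this is the case we solve. It is the hyperbolic counterpart of \( \R^2 \): the quotient of a \( \PSL_2(\R) \)-flow by the rotation subgroup is a Borel lamination by hyperbolic planes.

\subsection{Main results}

From now on \( G = \PSL_2(\R) \). It acts by M\"obius maps on the unit disk \( \D \) and on its boundary \( \Sc \), which we identify with \( \R/\Z \). The role that compressible sets play in \cite{Slu1} is taken here by amenable sets.

\begin{definition}
An invariant Borel subset \( Z \) of a \( G \)-flow is \emph{amenable} if there are Borel maps \( x \mapsto \nu_n^x \) on \( Z \), where \( \nu_n^x \) is a probability measure on the orbit of \( x \), such that \( \|\nu_n^x - \nu_n^y\| \to 0 \) in total variation whenever \( x, y \in Z \) lie in the same orbit. A statement holds \emph{up to an amenable set} if it holds after restriction to the complement of some amenable set.
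\end{definition}

This is the notion of \cite{JKL}, written for uncountable orbits. Finite unions of amenable sets are amenable. An amenable set is null for every invariant probability measure (Lemma~\ref{lem:null}), and more generally for every ergodic quasi-invariant measure for which the action is not amenable in the sense of \cite{Zim}.

Each orbit has a circle at infinity, and each point of the orbit, being a unit tangent vector, determines a point of this circle. Explicitly, fix \( x \in X \). For \( p = g^{-1}x \) let \( \beta_x(p) \in \Sc \) be the image under \( g \) of the boundary point \( 1 \in \mathbb{C} \), and let \( s_p \in \R \) be a lift of \( \beta_x(p) \). The \emph{Euler cocycle} of \( X \) is defined on triples from one orbit by
\[ e_X(p,q,r) = \lfloor s_r - s_p \rfloor - \lfloor s_q - s_p \rfloor - \lfloor s_r - s_q \rfloor \in \{0,1\}. \]
It does not depend on the lifts. Nor does it depend on \( x \), because \( \beta_{hx} = h \circ \beta_x \) and lifts of \( h \) to \( \R \) preserve the quantity \( \lfloor t - s \rfloor \).

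\begin{definition}
An orbit equivalence \( \phi : X \to Y \) \emph{preserves the bounded Euler class up to sign} if there are an invariant Borel function \( \sigma : X \to \{\pm 1\} \) and a bounded integer-valued Borel function \( \kappa \) on pairs from one orbit such that
\[ e_Y\bigl(\phi(p), \phi(q), \phi(r)\bigr) - \sigma(p)\, e_X(p,q,r) = \kappa(p,r) - \kappa(p,q) - \kappa(q,r). \]
\end{definition}

Our main result is that this class is the complete obstruction.

\begin{theorem}[see Theorem~\ref{thm:main}]\label{thm:A}
For an orbit equivalence \( \phi \) between \( G \)-flows the following are equivalent.
\begin{enumerate}
\item Up to an amenable set, \( \phi \) is parallel to a time change equivalence.
\item Up to an amenable set, \( \phi \) is parallel to a smooth time change equivalence.
\item Up to an amenable set, \( \phi \) preserves the bounded Euler class up to sign.
\end{enumerate}
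\end{theorem}

In particular, ergodic non-amenable flows are classified up to nonsingular time change equivalence by the orbit equivalence relation together with the bounded Euler class, taken up to sign. The theorem makes no assertion about the amenable part of a flow. Our second result shows that the new invariant does distinguish flows.

\begin{theorem}[see Theorem~\ref{thm:continuum}]\label{thm:B}
There are continuum many \( G \)-flows, each with an ergodic invariant probability measure, which are pairwise orbit equivalent by measure preserving maps, and no two of which are time change equivalent, even after discarding null sets.
\end{theorem}

The time changes excluded here need not respect the measures, so the result applies in Borel dynamics and in ergodic theory alike. We also show that the conclusion of Theorem~\ref{thm:RF} fails for \emph{every} ergodic probability preserving \( G \)-flow (Corollary~\ref{cor:every}). It is restored by integrability. With a theorem of U.~Bader, A.~Furman and R.~Sauer \cite{BFS}, our results imply that every \( L^1 \) orbit equivalence is almost everywhere parallel to a smooth time change equivalence (Theorem~\ref{thm:pmp}). The exponent is sharp, as the orbit equivalences in Theorem~\ref{thm:B} are \( L^p \) for all \( p < 1 \).

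The heart of Theorem~\ref{thm:A} is the implication from (1) to (3), which is a Borel analog of Nielsen's extension of surface homeomorphisms to the circle at infinity. Nielsen's argument uses compactness to obtain a quasi-isometry. We have no metric control, and on a single orbit a time change can be any homeomorphism. Section~\ref{sec:infinity} therefore proves an alternative that is valid for every homeomorphism of \( G \). Either it induces a monotone map of the circle, or it singles out finitely many points of the circle, or it can be used to cut the plane into large bounded pieces. The last two cases are confined to an amenable set.

Several ideas come from earlier work. The use of sparse invariant random sets to control paths at infinity is inspired by I.~Benjamini and O.~Schramm \cite{BS}. Section~\ref{sec:extension} adapts the extension of A.~Douady and C.~Earle \cite{DE}, including their Jacobian computation, from homeomorphisms to monotone maps. The passage between monotone maps and the bounded Euler class is the argument of \'E.~Ghys \cite{Ghy}, a version of which for measurable cocycles is due to A.~Savini \cite{Sav}. That a non-integrable coupling need not respect the circle was remarked in \cite{BFS}. The counting argument in Section~\ref{sec:examples} rests on a theorem of C.~Conley and B.~Miller \cite{CM}.

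\section{Equivariant families}

Fix an orbit equivalence \( \phi : X \to Y \) and define the Borel cocycle \( \alpha : G \times X \to G \) by
\[ \phi(hx) = \alpha(h,x)\phi(x). \]
The map \( g \mapsto g^{-1}x \) gives coordinates on the orbit of \( x \). Replacing \( x \) by \( hx \) multiplies these coordinates by \( h \) on the left. Let \( \pi : G \to \D \) be the circle bundle \( \pi(g) = g(0) \). Unless stated otherwise, distances and areas in \( \D \) are hyperbolic. The harmonic measure of \( z \in \D \) is denoted by \( \omega_z \), so that \( g_*\omega_z = \omega_{gz} \) and \( \omega_0 \) is the Lebesgue measure on \( \Sc \).

A family \( (u_x)_{x \in X} \) of maps \( G \to G \) or \( \Sc \to \Sc \) is \emph{equivariant} if \( (x,w) \mapsto u_x(w) \) is Borel and
\[ u_{hx} = \alpha(h,x) \circ u_x \circ h^{-1} \quad \text{for all } h \in G,\ x \in X. \]
Here \( G \) acts on itself by left multiplication.

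\begin{lemma}\label{lem:families}
The map \( \phi \) is parallel to a time change equivalence if and only if there is an equivariant family of homeomorphisms of \( G \). The same holds for smooth time change equivalences and diffeomorphisms.
\end{lemma}

\begin{proof}
Given \( \psi \) parallel to \( \phi \), write it in the coordinates based at \( x \) and \( \phi(x) \):
\begin{equation}\label{eq:coordinates}
\psi(g^{-1}x) = D_x(g)^{-1}\phi(x).
\end{equation}
Equivariance of \( (D_x) \) is the rule for changing coordinates. Conversely, given an equivariant family \( (D_x) \), put \( \psi(x) = D_x(e)^{-1}\phi(x) \). Since \( D_{g^{-1}x}(e) = \alpha(g^{-1},x)D_x(g) \), equation \eqref{eq:coordinates} holds.
\end{proof}

\begin{lemma}\label{lem:amenable}
An invariant Borel set \( Z \subseteq X \) is amenable in each of the following cases.
\begin{enumerate}[(a)]
\item There are Borel maps \( x \mapsto m_n^x \) from \( Z \) to the probability measures on \( \D \) such that \( \|m_n^{hx} - \alpha(h,x)_* m_n^x\| \to 0 \) for all \( h \in G \) and \( x \in Z \).
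\item There is a Borel map \( x \mapsto L_x \) from \( Z \) to the non-empty finite subsets of \( \Sc \) such that \( L_{hx} = \alpha(h,x)L_x \).
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), lift \( m_n^x \) to \( G \) using the uniform measure on the fibers of \( \pi \), and let \( \nu_n^x \) be the image of this lift under \( g \mapsto \phi^{-1}(g^{-1}\phi(x)) \).

In case (b), for \( z \in \D \) and \( \xi \in \Sc \) let \( \gamma \) be the unit speed ray from \( z \) to \( \xi \). Let \( m_n(z,\xi) \) be the average over \( t \in [0,n] \) of the normalized area on the unit ball around \( \gamma(t) \). Two rays ending at \( \xi \) approach each other after a shift of time, so \( \|m_n(z,\xi) - m_n(z',\xi)\| \to 0 \) for all \( z, z' \). Hence the averages of \( m_n(0,\xi) \) over \( \xi \in L_x \) satisfy (a).
\end{proof}

\begin{lemma}\label{lem:null}
Amenable sets are null for every invariant probability measure.
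\end{lemma}

\begin{proof}
Otherwise some amenable set carries an invariant probability measure \( \mu \). Let \( \lambda_n^x \) be the measure \( \nu_n^x \) written in the coordinates based at \( x \). Then \( \|\lambda_n^{hx} - h_*\lambda_n^x\| \to 0 \), so the probability measures \( \lambda_n = \int \lambda_n^x \, d\mu(x) \) on \( G \) satisfy \( \|\lambda_n - h_*\lambda_n\| \to 0 \) for every \( h \). Take a discrete free subgroup \( F_2 < G \) and an \( F_2 \)-equivariant Borel map \( G \to F_2 \). The images of the \( \lambda_n \) show that \( F_2 \) is amenable, which is false.
\end{proof}

Let \( \Gamma < G \) be the modular group, transferred from the upper half-plane to \( \D \), and let \( \lambda \) be the invariant probability measure on \( G/\Gamma \). The set \( \mathcal{C} \subseteq \Sc \) of cusps of \( \Gamma \) is countable and dense.

\begin{lemma}\label{lem:cusps}
If a Borel set \( A \subseteq \Sc \) has positive measure, then \( g\mathcal{C} \) meets \( A \) for \( \lambda \)-almost every \( g\Gamma \).
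\end{lemma}

\begin{proof}
Let \( p(A) \) be the probability that \( g\mathcal{C} \) meets \( A \). Then \( p(hA) = p(A) \) for all \( h \in G \). Fix \( \xi_0 \in \mathcal{C} \), and let \( \nu \) be the distribution of \( g\xi_0 \) when \( g \) is chosen uniformly from a fundamental domain for \( G/\Gamma \). We have \( \nu \ll \omega_0 \) and \( p \ge \nu \). By Fatou's theorem \( \sup_z \omega_z(A) = 1 \), so there are \( h_n \in G \) with \( \omega_0(h_nA) \to 1 \). Thus \( p(A) = p(h_nA) \ge \nu(h_nA) \to 1 \).
\end{proof}

\begin{definition}
A map \( f : \Sc \to \Sc \) is \emph{monotone} of sign \( \sigma \in \{\pm1\} \) if it has a right-continuous lift \( \tilde f : \R \to \R \) such that \( \sigma\tilde f \) is non-decreasing and \( \tilde f(t+1) = \tilde f(t) + \sigma \). It is \emph{non-degenerate} if it takes at least three values.
\end{definition}

Monotone maps may have jumps and intervals of constancy. For a non-degenerate map the sign is unique, and the lift is unique up to adding an integer. By a \emph{closed arc} we mean the projection to \( \Sc \) of an interval \( [s,t] \) with \( 0 \le t - s < 1 \).

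\section{Homeomorphisms at infinity}\label{sec:infinity}

No flows appear in this section. We study an arbitrary element \( D \) of the Polish group \( \Homeo(G) \), and keep track of what happens when \( D \) is replaced by \( kDh^{-1} \) for \( h, k \in G \).

For \( A \subseteq \D \) put \( D[A] = \pi D \pi^{-1}(A) \), so that \( (kDh^{-1})[hA] = kD[A] \). Since \( \pi \) is a circle bundle, this operation preserves open sets, closed sets, compact sets and connected sets. Call a decreasing sequence of subsets of \( \D \) \emph{vanishing} if every compact subset of \( \D \) meets only finitely many of its terms. A set \( K \) meets \( D[A] \) exactly when \( D^{-1}[K] \) meets \( A \), so vanishing sequences are preserved as well.

For \( \xi \in \Sc \) and \( n \ge 2 \), let \( B_n(\xi) \) be the open horoball at \( \xi \) of Euclidean radius \( 1/n \). Taking closures in \( \D \cup \Sc \), define
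\[ C(\xi) = \bigcap_n \overline{D[B_n(\xi)]}. \]
This is a decreasing intersection of continua, and it is contained in \( \Sc \). It is therefore a closed arc or the whole circle. The set of triples \( (D,\xi,z) \) with \( z \in D[B_n(\xi)] \) is open, so \( C(\xi) \) is a Borel function of \( (D,\xi) \).

\begin{lemma}\label{lem:separation}
Let \( \ell \) be the geodesic with endpoints \( \xi \) and \( \xi' \). Suppose that \( \pi g_n \) and \( \pi g_n' \) lie on opposite sides of \( \ell \) for all \( n \), and that \( \pi D g_n \to \eta \in \Sc \) and \( \pi D g_n' \to \eta' \in \Sc \). Then every closed arc containing \( \eta \) and \( \eta' \) meets \( C(\xi) \cup C(\xi') \).
\end{lemma}

\begin{proof}
The part of \( \ell \) outside \( B_n(\xi) \cup B_n(\xi') \) is compact for every \( n \). Hence all accumulation points of \( D[\ell] \) on \( \Sc \) belong to \( C(\xi) \cup C(\xi') \). If a closed arc containing \( \eta \) and \( \eta' \) misses this set, then it has a neighborhood whose trace \( V \) on \( \D \) is connected and disjoint from \( D[\ell] \). The set \( D^{-1}[V] \) is connected, misses \( \ell \), and contains \( \pi g_n \) and \( \pi g_n' \) for large \( n \). This is impossible.
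\end{proof}

We next mark the part of the circle along which the images of horoballs oscillate. Arguments of complex numbers are measured in full turns.

\begin{definition}
A path in \( \D \setminus \{0\} \) \emph{sweeps} a closed arc \( J \) if the range of a continuous branch of its argument contains a lift of \( J \) in its interior. A point \( \xi \in \Sc \) \emph{sweeps} \( J \) if every set \( D[B_n(\xi)] \) contains a path that sweeps \( J \). Let \( U(D) \) be the union of the interiors of the closed arcs that are swept by a set of points \( \xi \) of positive measure, and put
\[ \Lambda(D) = \Sc \setminus U(D). \]
\end{definition}

A subarc of a swept arc is swept, so it suffices to use \emph{rational} arcs, meaning those with endpoints in \( \mathbb{Q}/\Z \).

\begin{lemma}\label{lem:Lambda}
The closed set \( \Lambda(D) \) is a Borel function of \( D \), and \( \Lambda(kDh^{-1}) = k\Lambda(D) \). If \( \Lambda(D) \) has at least two points, then the set
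\[ \Xi = \bigl\{ \xi : C(\xi) \ne \Sc \text{ and the interior of } C(\xi) \text{ misses } \Lambda(D) \bigr\} \]
is conull in \( \Sc \).
\end{lemma}

\begin{proof}
A path contained in \( D[B_n(\xi)] \) remains so under small perturbations of \( (D,\xi) \). Thus ``\( \xi \) sweeps \( J \)'' is a \( G_\delta \) condition on \( (D,\xi) \), and \( \Lambda \) is Borel.

For \( k \in G \), the distance between \( kz/|kz| \) and \( k(z/|z|) \) tends to zero uniformly as \( |z| \to 1 \). Suppose that \( \xi \) sweeps \( J \) for \( D \). Since the sequence \( D[B_n(\xi)] \) is vanishing, it follows that \( h\xi \) sweeps \( kJ' \) for \( kDh^{-1} \) whenever \( J' \) is a closed arc in the interior of \( J \). Hence \( kU(D) \subseteq U(kDh^{-1}) \), and equality holds by symmetry.

Almost every \( \xi \) sweeps no rational arc whose interior meets \( \Lambda(D) \). We show that such a point belongs to \( \Xi \). For large \( n \) the connected open set \( O_n = D[B_n(\xi)] \) misses \( 0 \). Choose a component of its preimage in the universal cover of \( \D \setminus \{0\} \), and let \( I_n \subseteq \R \) be the range of the argument on this component. Then \( I_n \) is an open interval, and every closed arc with a lift in \( I_n \) is swept by a path in \( O_n \). The projection of \( I_n \) to \( \Sc \) is the radial projection of \( O_n \), and its closure contains \( C(\xi) \).

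Suppose that \( C(\xi) = \Sc \), so that each \( I_n \) has length at least one. Choose disjoint rational arcs around two points of \( \Lambda(D) \). For each \( n \), one of them has a lift in \( I_n \). As the sets \( O_n \) decrease, \( \xi \) sweeps one of the two arcs, which is a contradiction.

So \( C(\xi) \) is a closed arc. For large \( n \) the radial projection of \( O_n \) is then an open arc whose closure is a closed arc containing \( C(\xi) \). Hence \( \xi \) sweeps every closed arc in the interior of \( C(\xi) \), and this interior misses \( \Lambda(D) \).
\end{proof}

\begin{proposition}\label{prop:monotone}
To every \( D \) with \( \Lambda(D) \) infinite one can assign a monotone map \( f_D \) so that \( (D,\xi) \mapsto f_D(\xi) \) is Borel and \( f_{kDh^{-1}} = k f_D h^{-1} \).
\end{proposition}

\begin{proof}
We first collapse the gaps of \( \Lambda(D) \). Let \( \tilde\Lambda \subseteq \R \) be its preimage and put
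\[ \tilde q(t) = \sup\bigl\{ s \le t : \tilde\Lambda \cap [s,t] \text{ is infinite} \bigr\}. \]
This function is non-decreasing, commutes with integer translations, and is constant on each closed interval that contains finitely many points of \( \tilde\Lambda \). It descends to a map \( q : \Sc \to \Sc \) under which preimages of closed arcs are connected. For \( \xi \in \Xi \) the map \( q \) is constant on \( C(\xi) \). Denote its value there by \( f_0(\xi) \).

Let \( \xi_1, \xi_2, \xi_3, \xi_4 \in \Xi \) be distinct and cyclically ordered, and write \( \eta_i = f_0(\xi_i) \). We claim that
\begin{equation}\label{eq:link}
\eta_2, \eta_4 \notin \{\eta_1,\eta_3\} \implies \eta_2, \eta_4 \text{ lie in different components of } \Sc \setminus \{\eta_1,\eta_3\}.
\end{equation}
If not, some closed arc \( J \) contains \( \eta_2, \eta_4 \) and misses \( \eta_1, \eta_3 \). The connected set \( q^{-1}(J) \) contains \( C(\xi_2) \cup C(\xi_4) \) and misses \( C(\xi_1) \cup C(\xi_3) \). Small horoballs at \( \xi_2 \) and \( \xi_4 \) lie on opposite sides of the geodesic from \( \xi_1 \) to \( \xi_3 \), so this contradicts Lemma~\ref{lem:separation}.

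The case \( \eta_1 = \eta_3 \) of \eqref{eq:link} says that the fibers of \( f_0 \) are intervals of the cyclically ordered set \( \Xi \). The set of fibers thus inherits a cyclic order, and by \eqref{eq:link} the induced injection of this set into \( \Sc \) sends linked pairs to linked pairs. The cyclic order of four points is determined up to reversal by which pairs are linked. So if two triples of fibers have two members in common, their orientations are both preserved or both reversed. Any two triples are joined by a chain of such steps. Hence \( f_0 \) weakly preserves or weakly reverses the cyclic order.

By Lemma~\ref{lem:Lambda} the set \( \Xi \) is dense. Define \( f_D(\xi) \) as the limit of \( f_0 \) at \( \xi \) from the right along \( \Xi \). This is a monotone map. It is Borel in \( (D,\xi) \), being the limit of the averages in \( \mathbb{C} \) of \( f_0 \) over the arcs \( [\xi, \xi + 1/n] \). Finally, \( C \), \( \Lambda \), \( \Xi \) and \( q \) all transform in the natural way when \( D \) is replaced by \( kDh^{-1} \), and therefore so does \( f_D \).
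\end{proof}

At the other extreme, the oscillation of \( D \) produces bounded pieces.

\begin{proposition}\label{prop:wild}
To every \( D \) with \( \Lambda(D) = \es \) one can assign, in a Borel way, probability measures \( m_n^D \) on \( \D \) such that \( \|m_n^{kDh^{-1}} - k_* m_n^D\| \to 0 \) for all \( h, k \in G \).
\end{proposition}

\begin{proof}
For \( n \ge 2 \), let \( H_n \subseteq \D \) be the union of the \( \Gamma \)-translates of the horoball that is given by \( \operatorname{Im} z \ge n \) in the upper half-plane. These sets are closed and \( \Gamma \)-invariant, they form a vanishing sequence, and each contains a horoball at every point of \( \mathcal{C} \). For \( \theta = (g_1\Gamma, g_2\Gamma) \in (G/\Gamma)^2 \) put
\[ W_n(D,\theta) = D[g_1H_n] \cup g_2H_n. \]
This is a vanishing sequence of closed sets. We claim that for almost every \( \theta \) and all \( n \), every component of \( \D \setminus W_n(D,\theta) \) is bounded.

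Since \( U(D) = \Sc \), there are closed arcs \( J_1, \dots, J_l \) whose interiors cover \( \Sc \), each swept by a set of points of positive measure. By Lemma~\ref{lem:cusps}, for almost every \( \theta \) each \( J_i \) is swept by a point of \( g_1\mathcal{C} \). Fix such a \( \theta \) and fix \( n \). As \( g_2\mathcal{C} \) is dense, there are reals
\[ t_1 < \dots < t_m < t_{m+1} = t_1 + 1 \]
that project into \( g_2\mathcal{C} \), such that each \( [t_j, t_{j+1}] \) projects into some \( J_i \). For any \( r < 1 \) close enough to \( 1 \), the radial segments
\[ R_j = \bigl\{ \rho e^{2\pi i t_j} : r < \rho < 1 \bigr\} \]
lie in \( g_2H_n \). By the definition of sweeping, for each \( j \) the set \( D[g_1H_n] \cap \{|z| > r\} \) contains a path from \( R_j \) to \( R_{j+1} \) along which the argument changes by \( t_{j+1} - t_j \). Join consecutive paths within the segments \( R_j \). The result is a loop in \( W_n(D,\theta) \) that winds once around the disk \( \{|z| \le r\} \). If a component of \( \D \setminus W_n(D,\theta) \) meets this disk, then the loop winds once around each of its points. The component thus lies in the Euclidean convex hull of the loop, which is a compact subset of \( \D \). Letting \( r \to 1 \) proves the claim.

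Let \( V_n(D,\theta,z) \) be the component of \( z \) in \( \D \setminus W_n(D,\theta) \) if this component exists and is bounded, and the unit ball around \( z \) otherwise. The condition \( z \in W_n(D,\theta) \) is closed in \( (D,\theta,z) \). Lying in the same component of the complement is therefore an open condition, and \( V_n \) depends on its arguments in a Borel way. Let \( m_n(D,z) \) be the integral, with respect to \( \lambda \times \lambda \), of the normalized area on \( V_n(D,\theta,z) \). The identity \( W_n(kDh^{-1}, (h,k)\theta) = kW_n(D,\theta) \) and the invariance of \( \lambda \) give
\[ m_n(kDh^{-1}, kz) = k_* m_n(D,z). \]
For any \( z, z' \) and \( \theta \), the segment \( [z,z'] \) misses \( W_n(D,\theta) \) for large \( n \). By the claim, for almost every \( \theta \) we eventually have \( V_n(D,\theta,z) = V_n(D,\theta,z') \). Dominated convergence yields \( \|m_n(D,z) - m_n(D,z')\| \to 0 \). The measures \( m_n^D = m_n(D,0) \) are as required.
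\end{proof}

\section{Extending monotone maps}\label{sec:extension}

We now go in the opposite direction and extend every non-degenerate monotone map to a diffeomorphism. The barycentric extension of such a map is defined only between certain convex subsets of \( \D \), so we first stretch these subsets over the whole disk.

Let \( P \subseteq \Sc \) be a closed set with at least three points. For a \emph{gap} \( I \) of \( P \), that is, a component of \( \Sc \setminus P \), let \( \ell_I \) be the geodesic joining the endpoints of \( I \). It bounds the closed half-plane \( \Pi_I = \{ z : \omega_z(I) \ge 1/2 \} \). These half-planes are pairwise disjoint and form a locally finite family. The set
\[ \Omega(P) = \D \setminus \bigcup_I \Pi_I \]
is non-empty, open and convex.

\begin{lemma}\label{lem:stretch}
There are diffeomorphisms \( \Theta_P : \Omega(P) \to \D \), depending on \( P \) in a Borel way, such that \( \Theta_{hP} = h\Theta_Ph^{-1} \) for all \( h \in G \).
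\end{lemma}

\begin{proof}
For \( p \in \ell_I \) put
\[ w(p) = \frac13 \Bigl( 1 + \sum_{J \ne I} \frac{1}{\sinh^2 d(p,\ell_J)} \Bigr)^{-1}. \]
The reciprocal of \( \sinh d(p,\ell_J) \) is the tangent of half the visual angle of \( J \) at \( p \). These angles are summable, locally uniformly in \( p \), so the series converges locally uniformly. As a function of arc length on \( \ell_I \), the quantity \( u = \sinh d(p,\ell_J) \) is a positive solution of \( u'' = u \), and hence \( |u'| \le u \). Each derivative of \( u^{-2} \) is thus bounded by a constant multiple of \( u^{-2} \). It follows that \( w \) is smooth and positive. Moreover \( w \le 1/3 \), and for \( J \ne I \)
\[ w(p) \le \tfrac13 \tanh^2 d(p,\ell_J) \le \tfrac13 d(p,\ell_J). \]

Describe a point of \( \D \) by its projection \( p \) to \( \ell_I \) and its signed distance \( t \) from \( \ell_I \), with \( t \ge 0 \) on \( \Pi_I \). By the bounds on \( w \), the closed sets \( N_I = \{ t \ge -w(p) \} \) are pairwise disjoint and form a locally finite family. Fix once and for all a diffeomorphism \( \chi : (-\infty,0) \to \R \) that is the identity on \( (-\infty,-1/2] \). Define \( \Theta_P \) on \( N_I \cap \Omega(P) \) by
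\[ (p,t) \mapsto \bigl(p,\ w(p)\,\chi(t/w(p))\bigr), \]
and let it be the identity outside the sets \( N_I \). It maps \( N_I \cap \Omega(P) \) diffeomorphically onto \( N_I \) and is the identity near the boundary of \( N_I \).
\end{proof}

We recall the \emph{conformal barycenter} \cite[Section 2]{DE}. If \( \mu \) is a probability measure on \( \Sc \subseteq \mathbb{C} \) all of whose atoms have mass less than \( 1/2 \), then there is a unique \( w \in \D \) with
\[ \int \frac{\zeta - w}{1 - \bar w\zeta}\, d\mu(\zeta) = 0. \]
The assignment \( \mu \mapsto w \) commutes with all isometries of \( \D \).

Let \( f \) be a non-degenerate monotone map. Let \( P_f \) be the set of points near which \( f \) is not constant, and let \( Q_f \) be the closure of \( f(\Sc) \). By right-continuity both closed sets have at least three points, and \( Q_f \) is the support of \( f_*\omega_z \) for every \( z \). The atoms of \( f_*\omega_z \) come from the gaps of \( P_f \), so they all have mass less than \( 1/2 \) exactly when \( z \in \Omega(P_f) \). For such \( z \), let \( \Phi_f(z) \) be the barycenter of \( f_*\omega_z \). Clearly \( \Phi_{kfh^{-1}} = k\Phi_fh^{-1} \).

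\begin{lemma}\label{lem:DE}
The map \( \Phi_f \) is a diffeomorphism from \( \Omega(P_f) \) onto \( \Omega(Q_f) \).
\end{lemma}

\begin{proof}
After composing with complex conjugation we may assume that \( f \) has sign \( +1 \). By equivariance, any given point of the domain or of the target may be moved to \( 0 \).

\emph{The image lies in \( \Omega(Q_f) \).} Suppose that \( \Phi_f(z) = 0 \notin \Omega(Q_f) \). Then \( f_*\omega_z \) has mean zero and is supported in a closed semicircle. It is thus supported on two points, which is false.

\emph{The map is a local diffeomorphism.} Assume that \( 0 \in \Omega(P_f) \) and \( \Phi_f(0) = 0 \). The graph of \( \Phi_f \) is the zero set of the smooth function
\[ F(z,w) = \int \frac{f - w}{1 - \bar w f}\, d\omega_z = c_1 z + c_{-1}\bar z - w + \bar w \int f^2\, d\omega_0 + O\bigl(|z|^2 + |w|^2\bigr), \]
where \( c_j \) are the Fourier coefficients of \( f \). Since \( f^2 \) is not almost everywhere constant, \( |\int f^2 d\omega_0| < 1 \). By the implicit function theorem \( \Phi_f \) is smooth near \( 0 \), and its differential at \( 0 \) is invertible provided that \( |c_1| \ne |c_{-1}| \). Put
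\[ A(u) = \int_0^1 \sin 2\pi\bigl(\tilde f(t+u) - \tilde f(t)\bigr)\, dt. \]
Expanding \( |c_{\pm1}|^2 \) as double integrals and using \( A(1-u) = -A(u) \), we obtain
\[ |c_1|^2 - |c_{-1}|^2 = 2\int_0^1 A(u)\sin 2\pi u\, du = 2\int_0^{1/2} \bigl(A(u) + A(\tfrac12 - u)\bigr) \sin 2\pi u\, du. \]
Let \( S(t,u) \ge 0 \) be the Euclidean area of the inscribed, possibly degenerate, quadrilateral with consecutive vertices
\[ f(t),\quad f(t+u),\quad f(t+\tfrac12),\quad f(t+\tfrac12+u). \]
This area is half the sum of the sines of the four central angles, so
\[ A(u) + A(\tfrac12 - u) = \int_0^1 S(t,u)\, dt. \]
As \( 0 \in \Omega(P_f) \), the map \( f \) is not constant on any semicircle, and so \( f(t) \ne f(t+\frac12) \) for all \( t \). The measure \( f_*\omega_0 \) is not carried by these two points. Hence for each \( t \) there is a set of \( u \in (0,\frac12) \) of positive measure for which the quadrilateral has at least three distinct vertices, and then \( S(t,u) > 0 \). Thus \( |c_1| > |c_{-1}| \).

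\emph{The map is proper.} Suppose that \( z_n \in \Omega(P_f) \) and \( \Phi_f(z_n) \to 0 \in \Omega(Q_f) \). Pass to a subsequence along which \( z_n \to z \in \D \cup \Sc \) and \( f_*\omega_{z_n} \) converges weakly to a measure \( \mu \). Then \( \mu \) has mean zero.

If \( z \in \Sc \), then \( \mu \) is carried by the one-sided limits of \( f \) at \( z \), which must be antipodal. The jump of \( f \) at \( z \) is then a gap of \( Q_f \) of length \( 1/2 \), contrary to \( 0 \in \Omega(Q_f) \). If \( z \in \D \setminus \Omega(P_f) \), then \( \mu = f_*\omega_z \) has mean zero and an atom of mass at least \( 1/2 \). It is then supported on two points, which is again false. So \( z \in \Omega(P_f) \).

A proper local diffeomorphism between connected manifolds is a covering. Since \( \Omega(Q_f) \) is convex, \( \Phi_f \) is a diffeomorphism onto it.
\end{proof}

\begin{proposition}\label{prop:extension}
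To every non-degenerate monotone map \( f \) one can assign a diffeomorphism \( D_f \) of \( G \) so that \( D_{kfh^{-1}} = kD_fh^{-1} \), and so that Borel families of maps give Borel families of diffeomorphisms.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:stretch} and~\ref{lem:DE}, the map \( \Psi_f = \Theta_{Q_f} \circ \Phi_f \circ \Theta_{P_f}^{-1} \) is a diffeomorphism of \( \D \), and \( \Psi_{kfh^{-1}} = k\Psi_fh^{-1} \). Identify \( G \) with the unit tangent bundle of \( \D \) and put
\[ D_f(v) = d\Psi_f(v)/\|d\Psi_f(v)\|. \]
The same formula applied to \( \Psi_f^{-1} \) gives the inverse. Each step of the construction takes an integral, a pointwise limit, or the unique solution of a Borel equation, and so preserves Borel dependence on parameters.
\end{proof}

\section{The bounded Euler class}

\begin{theorem}\label{thm:main}
Let \( \phi : X \to Y \) be an orbit equivalence between \( G \)-flows. If one of the following statements holds up to an amenable set, then so do the others.
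\begin{enumerate}[(i)]
\item \( \phi \) is parallel to a time change equivalence.
\item \( \phi \) is parallel to a smooth time change equivalence.
\item There is an equivariant family \( (f_x) \) of monotone maps.
\item \( \phi \) preserves the bounded Euler class up to sign.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (ii) \( \Rightarrow \) (i) is trivial. Note also that in (iii) the set of \( x \) for which \( f_x \) is degenerate is amenable, by Lemma~\ref{lem:amenable}(b) with \( L_x = f_x(\Sc) \). When using (iii) we may therefore assume that every \( f_x \) is non-degenerate.

(i) \( \Rightarrow \) (iii). Let \( (D_x) \) be the family given by Lemma~\ref{lem:families}. The map \( x \mapsto D_x \in \Homeo(G) \) is Borel, since the Borel structure of \( \Homeo(G) \) is generated by evaluations. By Lemma~\ref{lem:Lambda} we have \( \Lambda(D_{hx}) = \alpha(h,x)\Lambda(D_x) \). The set where \( \Lambda(D_x) \) is empty is amenable by Proposition~\ref{prop:wild} and Lemma~\ref{lem:amenable}(a). The set where it is finite and non-empty is amenable by Lemma~\ref{lem:amenable}(b). On the remaining set take \( f_x = f_{D_x} \) from Proposition~\ref{prop:monotone}.

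(iii) \( \Rightarrow \) (ii). Apply Lemma~\ref{lem:families} to the family \( (D_{f_x}) \) from Proposition~\ref{prop:extension}.

(iii) \( \Rightarrow \) (iv). Fix \( x \) and let \( \sigma \) be the sign of \( f_x \). For \( p \) in the orbit of \( x \), choose a lift \( s_p \) of \( \beta_x(p) \). Let \( t_p \) be the lift of \( \beta_{\phi(x)}(\phi(p)) \) that lies in \( [\tilde f_x(s_p), \tilde f_x(s_p) + 1) \). Define
\begin{equation}\label{eq:kappa}
\kappa(p,q) = \lfloor t_q - t_p \rfloor - \sigma\lfloor s_q - s_p \rfloor.
\end{equation}
Adding \( 1 \) to \( s_p \) adds \( \sigma \) to \( t_p \), and changing the lift \( \tilde f_x \) adds the same integer to all \( t_p \). Replacing \( x \) by \( hx \) amounts to applying a lift of \( h \) to all \( s_p \) and a lift of \( \alpha(h,x) \) to all \( t_p \). None of these changes affects \( \kappa \), which is thus a well defined Borel function. Since
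\[ |\tilde f_x(s') - \tilde f_x(s) - \sigma(s' - s)| \le 1, \]
we have \( |\kappa| \le 4 \). The required identity is immediate from the definition of the Euler cocycle.

(iv) \( \Rightarrow \) (iii). By \cite{Kec} there is a Borel set \( T \subseteq X \) that meets every orbit in a non-empty countable set. Fix \( x \), write \( \sigma = \sigma(x) \), and for \( p \in T \cap Gx \) choose arbitrary lifts \( s_p \) of \( \beta_x(p) \) and \( t_p \) of \( \beta_{\phi(x)}(\phi(p)) \). By (iv), the integers
\[ c(p,q) = \lfloor t_q - t_p \rfloor - \sigma\lfloor s_q - s_p \rfloor - \kappa(p,q) \]
satisfy \( c(p,r) = c(p,q) + c(q,r) \). So \( c(p,q) = n_q - n_p \) for some integers \( n_p \). After replacing \( t_p \) by \( t_p - n_p \), equation \eqref{eq:kappa} holds. Subject to this equation, the set
\[ \Sigma_x = \bigl\{ (s_p + n,\ t_p + \sigma n) : p \in T \cap Gx,\ n \in \Z \bigr\} \]
is independent of the choices up to a vertical translation by an integer. Since \( \kappa \) is bounded, the function \( t - \sigma s \) is bounded on \( \Sigma_x \). Therefore
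\[ \tilde f_x(s) = \sigma \inf\bigl\{ \sigma t' : (s',t') \in \Sigma_x,\ s' > s \bigr\} \]
is finite, and it is the lift of a monotone map \( f_x \) of sign \( \sigma \). The infimum is over a countable set, so the family is Borel by the Luzin--Novikov theorem. It is equivariant because \( \Sigma_{hx} \) is the image of \( \Sigma_x \) under a lift of \( h \times \alpha(h,x) \).
\end{proof}

More can be said when \( X \) and \( Y \) carry invariant probability measures \( \mu \) and \( \nu \). Call \( \phi \) \emph{measure preserving} if \( \phi_*\mu = \nu \) and \( \phi \) preserves the Haar measure on every orbit. Write \( |g| = d(0,g(0)) \). We say that a measure preserving \( \phi \) is an \emph{\( L^p \) orbit equivalence} if \( \int |\alpha(h,x)|^p\, d\mu(x) < \infty \) for every \( h \), and the same holds for the cocycle of \( \phi^{-1} \).

\begin{theorem}\label{thm:pmp}
Let \( \phi : X \to Y \) be an orbit equivalence, and let \( \mu \) and \( \nu \) be invariant probability measures such that \( \phi_*\mu \) is equivalent to \( \nu \).
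\begin{enumerate}[(a)]
\item Let \( \psi \) be a time change equivalence parallel to \( \phi \), and define \( D_x \) by \eqref{eq:coordinates}. For almost every \( x \) there is a homeomorphism \( f_x \) of \( \Sc \) such that \( \pi D_x(g) \to f_x(\xi) \) whenever \( \pi g \to \xi \in \Sc \).
\item If \( \phi \) is an \( L^1 \) orbit equivalence, then it is parallel to a smooth time change equivalence on an invariant conull set.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We first check that a \( G \)-invariant random non-empty closed set \( L \subseteq \Sc \) is almost surely the whole circle. Let \( h \) be hyperbolic, with repelling point \( \xi^- \) and attracting point \( \xi^+ \). If \( \xi^- \notin L \), then \( h^nL \to \{\xi^+\} \). By Poincar\'e recurrence, almost every such \( L \) equals \( \{\xi^+\} \). Using two choices of \( \xi^+ \), we see that \( \xi^- \in L \) almost surely. Now let \( \xi^- \) run over a countable dense set.

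By Lemma~\ref{lem:null} and the proof of Theorem~\ref{thm:main}, the map \( f_x = f_{D_x} \) is defined and non-degenerate almost everywhere. The set \( P_{f_x} \) is a \( G \)-equivariant function of \( x \), while \( \Lambda(D_x) \) and \( Q_{f_x} \) are \( G \)-equivariant functions of \( \phi(x) \). So all three equal \( \Sc \) almost everywhere. For such \( x \), the map \( f_x \) has no jumps and no intervals of constancy, and is thus a homeomorphism. In the proof of Proposition~\ref{prop:monotone} the map \( q \) is then the identity, so \( C(\xi) = \{f_x(\xi)\} \) for all \( \xi \in \Xi \).

Suppose that \( \pi g_n \to \xi \) and \( \pi D_xg_n \to \eta \). Choose a short arc \( J \) that has endpoints in \( \Xi \) and contains \( \xi \) in its interior, and choose \( \xi' \in \Xi \setminus J \). By Lemma~\ref{lem:separation}, every closed arc containing \( \eta \) and \( f_x(\xi') \) contains an endpoint of \( f_x(J) \). Hence \( \eta \in f_x(J) \). Shrinking \( J \) gives \( \eta = f_x(\xi) \).

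(b) It is proved in \cite{BFS} that every integrable self-coupling of the isometry group of \( \D \) admits a measurable map to \( \Homeo(\Sc) \) that is equivariant for both actions. The orbit equivalence \( \phi \) defines an integrable self-coupling of the index two subgroup \( G \), and we apply this theorem to the induced coupling. In terms of cocycles, and after the usual modification on a null set \cite[Appendix B]{Zim}, we obtain an equivariant family of homeomorphisms of \( \Sc \) on an invariant conull Borel set. Proposition~\ref{prop:extension} and Lemma~\ref{lem:families} finish the proof.
\end{proof}

\section{Flows induced from the modular group}\label{sec:examples}

We position \( \Gamma \) as follows. Let \( b \) be the rotation of \( \D \) by one third of a turn. Let \( a \) be the half-turn that exchanges the points \( 0, 1/3 \in \R/\Z \) and fixes the point of the geodesic between them that is nearest to the center of \( \D \). Then \( \Gamma = \langle a \rangle * \langle b \rangle \). Fix a Borel fundamental domain \( \mathcal{F} \ni e \) for \( G/\Gamma \) such that, for \( g \in \mathcal{F} \), the point \( \pi(g^{-1}) \) lies in the standard fundamental triangle of the modular group.

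Let \( \Gamma \) act freely, ergodically and by measure preserving Borel maps on a standard probability space \( (M,\mu) \). For a \( b \)-invariant Borel set \( A \subseteq M \), define a new action \( *_A \) of \( \Gamma \) by
\[ a *_A y = ay, \qquad b *_A y = \begin{cases} b^{-1}y & \text{if } y \in A, \\ by & \text{if } y \notin A. \end{cases} \]
Applying a reduced word to \( y \) in the new action amounts to applying a reduced word of the same length in the old one. Hence \( *_A \) is free. It preserves \( \mu \) and has the same orbits as the original action.

Let \( X_A \) be the induced \( G \)-flow, that is, the quotient of \( G \times M \) by the relations \( [g\gamma, y] = [g, \gamma *_A y] \). It is identified with \( \mathcal{F} \times M \), and \( \lambda \times \mu \) is an ergodic invariant probability measure on it. Invariant Borel subsets of \( X_A \) correspond to invariant Borel subsets of \( M \) of the same measure. The identity map of \( \mathcal{F} \times M \) is a measure preserving orbit equivalence
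\[ \phi_{A,A'} : X_A \to X_{A'}. \]
Geometrically, the leaves of \( X_A \) are tiled by ideal triangles, and passing to \( X_{A'} \) reverses the cyclic order of the neighbors of the triangles marked by \( A \triangle A' \).

\begin{lemma}\label{lem:Lp}
The map \( \phi_{A,A'} \) is an \( L^p \) orbit equivalence for all \( 0 < p < 1 \).
\end{lemma}

\begin{proof}
Fix \( h \in G \). For \( g \in \mathcal{F} \) write \( hg = g'\gamma \) with \( g' \in \mathcal{F} \) and \( \gamma \in \Gamma \). Then \( \alpha(h,[g,y]) = g'\gamma'g^{-1} \), where \( \gamma' *_{A'} y = \gamma *_A y \), and \( \gamma' \) has the same word length as \( \gamma \). Let \( v \) be the height of \( \pi(g^{-1}) \) in the upper half-plane. For large \( v \), the element \( \gamma \) is a horizontal translation by \( O(v) \), and for bounded \( v \) it ranges over a finite set. Also \( |g| \) and \( |g'| \) are \( O(v) \). So \( |\alpha(h,[g,y])| = O(v) \). The area form is \( du\, dv/v^2 \), and \( \int_1^\infty v^{p-2}\, dv < \infty \). The inverse map is \( \phi_{A',A} \), to which the same estimate applies.
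\end{proof}

\begin{proposition}\label{prop:flip}
If \( 0 < \mu(A \triangle A') < 1 \), then \( \phi_{A,A'} \) is not parallel to a time change equivalence on any invariant conull Borel set.
\end{proposition}

\begin{proof}
Suppose that it is. By Theorem~\ref{thm:main} and Lemma~\ref{lem:null}, there is an equivariant family of non-degenerate monotone maps on an invariant conull set. By ergodicity we may assume that their sign \( \sigma \) is constant. Write \( f_y \) for the map attached to \( [e,y] \), and write \( \gamma y \) for \( \gamma *_A y \). Let \( \epsilon(y) = -1 \) on \( A \triangle A' \) and \( \epsilon(y) = 1 \) elsewhere, and put
\[ \tau = \int \epsilon\, d\mu = 1 - 2\mu(A \triangle A'). \]
We shall show that \( \tau = \sigma \), which contradicts \( |\tau| < 1 \).

Equivariance gives \( f_{ay} \circ a = a \circ f_y \) and \( f_{by} \circ b = b^{\epsilon(y)} \circ f_y \). Let \( \tilde b(t) = t + 1/3 \). Let \( \tilde a \) be the lift of \( a \) with \( \tilde a(0) = 1/3 \) and \( \tilde a(1/3) = 1 \), so that \( \tilde a^2(t) = t + 1 \). Normalize the lifts \( \tilde f_y \) by \( \tilde f_y(0) \in [0,1) \). There are then bounded integer-valued Borel functions \( m \) and \( n \) such that
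\[ \tilde f_{ay} \circ \tilde a = \tilde a \circ \tilde f_y + m(y), \qquad \tilde f_{by} \circ \tilde b = \tilde b^{\epsilon(y)} \circ \tilde f_y + n(y). \]
Apply the first identity twice and the second three times. Since \( \tilde f_y(t+1) = \tilde f_y(t) + \sigma \) and \( \epsilon \) is \( b \)-invariant, we get
\[ m(y) + m(ay) = \sigma - 1, \qquad n(y) + n(by) + n(b^2y) = \sigma - \epsilon(y). \]
Hence \( \int m\, d\mu = (\sigma - 1)/2 \) and \( \int n\, d\mu = (\sigma - \tau)/3 \).

Put \( L_1 = \tilde a\tilde b - 1 \) and \( L_{-1} = \tilde a\tilde b^{-1} \). Since \( \tilde a \) maps \( [1/3,1] \) onto \( [1,4/3] \), both maps send \( [0,1/3] \) into itself. They are increasing and commute with integer translations, so any composition of them moves every point by at most \( 2 \). The identities for \( \tilde a \) and \( \tilde b \) combine to
\[ \tilde f_{aby} \circ L_1 = L_{\epsilon(y)} \circ \tilde f_y + \rho(y), \qquad \rho(y) = \frac{1 + \epsilon(y)}{2} + n(y) + m(by) - \sigma \in \Z. \]
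Iterating this relation and evaluating at \( 0 \) shows that the sums \( \sum_{j < N} \rho((ab)^jy) \) are bounded uniformly in \( N \) and \( y \). As \( ab \) preserves \( \mu \), it follows that
\[ 0 = \int \rho\, d\mu = \frac{1+\tau}{2} + \frac{\sigma - \tau}{3} + \frac{\sigma - 1}{2} - \sigma = \frac{\tau - \sigma}{6}. \qedhere \]
\end{proof}

Proposition~\ref{prop:flip} rules out only those time changes that match the orbits in a prescribed way. To deal with the others we choose \( M \) so that few matchings exist. Let \( M \) be the free part of the action of \( \Gamma \cong \PSL_2(\Z) \) on \( \mathbb{T}^2/\{\pm1\} \), with the image \( \mu \) of the Lebesgue measure. This action is ergodic. Since \( \Gamma \) is not amenable, its orbit equivalence relation \( \mathsf{E} \) is not hyperfinite on any set of positive measure.

Conley and Miller \cite{CM} proved that the orbit equivalence relation of \( \mathrm{SL}_2(\Z) \) on \( \mathbb{T}^2 \) is \emph{projectively separable}. A Borel choice of representatives embeds \( \mathsf{E} \) into that relation, so their theorem gives the following.

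\begin{theorem}[C.~Conley and B.~Miller]\label{thm:CM}
There is a Borel set \( R \subseteq M \times M \) with countable vertical sections such that, for every Borel set \( B \subseteq M \) and every countable-to-one Borel homomorphism \( u : B \to M \) from \( \mathsf{E}|_B \) to \( \mathsf{E} \), one has \( (y,u(y)) \in R \) for \( \mu \)-almost every \( y \in B \).
\end{theorem}

\begin{theorem}\label{thm:continuum}
There is a family of continuum many \( G \)-flows with ergodic invariant probability measures such that
\begin{enumerate}
\item between any two of them there is an orbit equivalence that is measure preserving and \( L^p \) for all \( 0 < p < 1 \);
\item no two of them have time change equivalent restrictions to invariant conull Borel sets.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose an increasing family of \( b \)-invariant Borel sets \( A_t \subseteq M \), \( 0 \le t \le 1/2 \), with \( \mu(A_t) = t \), and write \( X_t = X_{A_t} \). These flows satisfy (1) by Lemma~\ref{lem:Lp}. Join \( s \) and \( t \) by an edge if \( X_s \) and \( X_t \) have time change equivalent restrictions to invariant conull Borel sets. It suffices to show that every vertex has countably many neighbors. The graph then has continuum many components, and we take one flow from each.

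Suppose that \( t_0 \) has uncountably many neighbors \( t \). For each of them fix a time change equivalence \( \psi_t \) from the part of \( X_t \) that lies over an invariant conull Borel set \( M_t \subseteq M \) onto an invariant subset of \( X_{t_0} \). For \( y \in M_t \), let \( u_t(y) \) be the second coordinate of \( \psi_t([e,y]) \in \mathcal{F} \times M \). The map \( u_t \) is a Borel reduction of \( \mathsf{E}|_{M_t} \) to \( \mathsf{E} \), and in particular is countable-to-one.

By the Luzin--Novikov theorem, the set \( R \) from Theorem~\ref{thm:CM} is covered by the graphs of countably many Borel functions \( r_j \). So for some \( j \), the set \( \{ u_t = r_j \} \) has positive measure for uncountably many \( t \). Two of these sets must intersect in positive measure. Thus there are \( s \ne t \) for which the invariant set
\[ M' = \bigl\{ y \in M_s \cap M_t : u_s(y) \mathrel{\mathsf{E}} u_t(y) \bigr\} \]
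has positive measure, and hence is conull. Over \( M' \), the map \( \psi_t^{-1} \circ \psi_s \) is a time change equivalence parallel to \( \phi_{A_s,A_t} \). This contradicts Proposition~\ref{prop:flip}.
\end{proof}

The special choice of \( M \) was needed only for counting. Orbit equivalences that cannot be made into time changes exist for every ergodic probability preserving flow.

\begin{corollary}\label{cor:every}
Let \( X \) be a \( G \)-flow with an ergodic invariant probability measure. After discarding null sets, there is a nonsingular orbit equivalence from \( X \) onto another such flow that is not parallel to a time change equivalence on any invariant conull set.
\end{corollary}

\begin{proof}
Let \( \mathsf{R} \) be the ergodic probability preserving relation induced on a cocompact cross section of \( X \). It is almost everywhere treeable \cite{CGMT}, and its first \( L^2 \)-Betti number is positive and finite \cite{KPV}. Its cost therefore lies in \( (1,\infty) \) \cite{Gab}, so \( \mathsf{R} \) is stably isomorphic to an ergodic treeable relation of cost \( 2 \). By \cite{Hjo}, the latter is generated by a free action of \( F_2 \). Realize \( F_2 \) as a subgroup of finite index in \( \Gamma \) and induce. This gives a free ergodic action of \( \Gamma \) on a probability space \( (M,\mu) \) whose orbit equivalence relation is stably isomorphic to \( \mathsf{R} \).

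Form the flows \( X_A \) over this \( M \). The flows \( X \) and \( X_\es \) have stably isomorphic cross section relations, so there is a nonsingular orbit equivalence \( \phi \) between invariant conull subsets of them. Choose \( A \) with \( \mu(A) = 1/2 \). If both \( \phi \) and \( \phi_{\es,A} \circ \phi \) were parallel to time change equivalences on invariant conull sets, then so would be \( \phi_{\es,A} \). This is excluded by Proposition~\ref{prop:flip}.
\end{proof}

\end{document}
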